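\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\Tree}{\mathcal T}
\newcommand{\JJ}{\mathcal J}
\newcommand{\m}{\mathbf m}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\title[Good sequences admit no Borel characterization]{Good Sequences for the Pointwise Ergodic Theorem Admit No Borel Characterization}
\author{Claude}
\date{Autonomous unpublished manuscript}

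\begin{document}

\begin{abstract}
We study Bellow's problem of characterizing the sequences along which the pointwise ergodic theorem holds. For every $1\le p\le\infty$ we prove that the universally $L^p$-good sequences form a complete coanalytic set, so that no Borel characterization exists. This remains true among sets of density one half whose balanced exponential sums decay uniformly at any prescribed rate slower than $(\log M)^{-1/2}$, and the exponent is optimal. For $p>1$ the same holds inside the squares, the higher powers and the primes. We also show that goodness is not determined by the absolute values of these exponential sums.
\end{abstract}
\maketitle

\section{Introduction}

Ergodic averages sampled along a subsequence of the integers need not inherit the almost-everywhere convergence given by Birkhoff's theorem. In 1981 Bellow asked which subsequences do. She proposed the squares and the primes as test cases and called for an intrinsic characterization \cite{Bel}; see \cite{DMW} for a recent account of her program. The test cases were settled for $p>1$ by Bourgain and Wierdl \cite{B1,B2,Wie}, and both fail at $p=1$ by work of Buczolich--Mauldin and LaVictoire \cite{BM,LaV}. Lacunary sequences, and some sublacunary ones, fail even for indicator functions \cite{SSOP,MRW}. Convergence is known for many Hardy field sequences \cite{BKQW}, now including some of superpolynomial growth \cite{DMW}. The characterization problem itself has remained open.

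By a system we mean an invertible measure-preserving transformation $T$ of a probability space $(X,\mu)$. For an infinite set $S=\{a_1<a_2<\cdots\}\subseteq\N$, put
\[
A_N^Sf(x):=\frac1N\sum_{n=1}^Nf(T^{a_n}x).
\]
The set $S$ is \emph{universally $L^p$-good} if $A_N^Sf$ converges almost everywhere for every system and every $f\in L^p(X)$. Let $\mathcal G_p$ be the class of such sets. It is a subset of the Polish space of infinite subsets of $\N$, with the topology inherited from $\{0,1\}^{\N}$.

Special families of averages do have usable criteria. For moving averages there is the cone condition of Bellow, Jones and Rosenblatt \cite{BJR}. For polynomial orbits over short intervals, Fragkos, Mousavi and Stokolosa obtain convergence or sweeping out from the growth of the starting times \cite{FMS}. Conditions of this kind, like maximal and variational inequalities on $\Z$, are built by countably many operations from statements about finitely many terms. In other words, they are Borel. Whether a class is Borel is the customary formal version of a characterization problem. It is in this sense that Solovay and Kaufman gave a negative solution for closed sets of uniqueness (see \cite{KL}), and Foreman, Rudolph and Weiss for the isomorphism problem \cite{FRW}; see also \cite{AK} for everywhere convergent Fourier series.

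Our first result answers Bellow's question negatively in the same sense. Throughout, $\A$ denotes either the set of $d$-th powers for some $d\geq1$, or the set of primes. We call $p$ \emph{admissible} if $1<p\le\infty$, or if $p=1$ and $\A=\N$. By the theorems of Birkhoff, Bourgain and Wierdl, $\A\in\mathcal G_p$ for admissible $p$.

\begin{theorem}\label{t:main}
For every $1\le p\le\infty$, the class $\mathcal G_p$ is complete coanalytic. In particular, it is not Borel. The same is true of $\{S\in\mathcal G_p:S\subseteq\A\}$ for every admissible $p$.
\end{theorem}

Norm convergence already involves a quantifier over all frequencies, so one might hope for a Borel criterion once the mean ergodic theorem and the maximal inequality are granted. There is none, even when the mean theorem holds with a uniform rate. For $S\subseteq\A$ define the balanced exponential sums
\[
\m_M^S(\xi):=\frac1{|\A\cap[1,M]|}\sum_{m\in\A\cap[1,M]}\bigl(2\cdot\mathbf 1_S(m)-1\bigr)e^{2\pi i m\xi}.
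\]
The terminology for trees is recalled in Section~\ref{s:notation}.

\begin{theorem}\label{t:reduction}
Let $\omega\colon[2,\infty)\to[1,\infty)$ be nondecreasing and unbounded. There is a continuous map $\Tree\mapsto S(\Tree)$, from trees on $\N$ to subsets of $\A$ of relative density $1/2$, with the following properties.
\begin{enumerate}
\item[(i)] For every tree $\Tree$ and every $M\geq2$,
\[
\sup_{\xi}\bigl|\m_M^{S(\Tree)}(\xi)\bigr|\lesssim\frac{\omega(M)}{\sqrt{\log M}}.
\]
\item[(ii)] If $\Tree$ is well-founded, then $S(\Tree)\in\mathcal G_p$ for every admissible $p$.
\item[(iii)] If $\Tree$ has an infinite branch, then there is a real-analytic skew product $T(x,y)=(x+\alpha,y+h(x))$ of $\TT^2$ such that, for $f(x,y)=e^{2\pi iy}$, the averages $A_N^{S(\Tree)}f$ diverge at every point.
\end{enumerate}
\end{theorem}

All the sets $S(\Tree)$ inherit the maximal inequalities of $\A$, and they satisfy the mean ergodic theorem with the same limit as $\A$. The exponent in (i) is sharp. A bound $O((\log M)^{-\gamma})$ with $\gamma>1/2$ forces goodness by a classical argument; see \cite{Fan} and Remark~\ref{r:sharp}. It is not new that positive density and norm convergence do not imply pointwise convergence. Such examples are attributed to Thouvenot and Weiss, and \cite{BPK} is a recent study of convergence and non-convergence for uniform weights. The content of Theorem~\ref{t:reduction} is that no Borel condition separates such examples from the good sets.

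A criterion modelled on Weyl's could quantify over frequencies, and so need not be Borel. The next result shows that it cannot depend only on the size of the exponential sums, modulo square-summable errors.

\begin{theorem}\label{t:size}
There are sets $S,S'\subseteq\A$ of relative density $1/2$ such that $S\notin\mathcal G_\infty$, $S'\in\mathcal G_p$ for every admissible $p$, and
\[
\sum_{J\geq1}\ \sup_{2^J\le M<2^{J+1}}\ \sup_\xi\Bigl|\,|\m_M^S(\xi)|-|\m_M^{S'}(\xi)|\,\Bigr|^2<\infty .
\]
\end{theorem}

Without the inner absolute values this would be impossible, again by Remark~\ref{r:sharp}. Theorem~\ref{t:reduction} also has consequences whose statements involve no descriptive set theory. Here $\mathcal V^\rho$ is the usual $\rho$-variation seminorm.

\begin{corollary}\label{c:tests}
\textup{(a)} Given countably many systems on standard probability spaces, there is a set $S\notin\mathcal G_\infty$ such that $A_N^Sf$ converges almost everywhere for every integrable $f$ on each of them.

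\textup{(b)} There is a set $S\in\mathcal G_1$ of density $1/2$ for which the estimate
$\|\mathcal V^\rho(A^S_Nf:N\in\N)\|_{\ell^2(\Z)}\lesssim_\rho\|f\|_{\ell^2(\Z)}$
fails for every $\rho<\infty$.
\end{corollary}

Bellow's question was posed informally, and our results do not exclude a reformulation of goodness that both quantifies over an uncountable family and uses the phases of the exponential sums. We also leave two specific questions open. We do not know whether the endpoint bound $O((\log M)^{-1/2})$ forces goodness, or whether the sets that are good for all mixing systems form a Borel class.

We now describe the proofs. The starting point is the device behind the sweeping-out theorem of \cite[Section~5]{FMS}. There, frequencies are built one digit at a time, with a digit for each selected scale, so that the multipliers at finitely many scales realize a prescribed diagonal pattern. We use infinitely many groups of scales, one for each finite sequence of integers, and prescribe instead the ancestor relation of a tree. At the scales of a given node, the set $S(\Tree)$ resonates only with frequencies whose nonzero digits occupy the places of that node and its ancestors. A single frequency therefore resonates only along a chain, which is finite when the tree is well-founded. For the powers and the primes, resonances are repeated at all rational translates. We control these by Bourgain's decomposition according to the size of the denominator, which is also used in \cite[Section~3]{FMS}.

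Along an infinite branch the digits assemble into a rotation number $\alpha$, and we build a skew product from an infinite sum of coboundaries, following Furstenberg \cite{Fur}. To obtain (i), each node spreads its resonance over about $q$ frequencies of size $q^{-1/2}$. It uses about $q$ dyadic scales, one for each possible position of the initial point. This balance produces the exponent $1/2$.

Section~\ref{s:notation} contains notation and the classical exponential sum estimates. The sets are constructed in Section~\ref{s:construction}. Parts (ii) and (iii) of Theorem~\ref{t:reduction} are proved in Sections~\ref{s:convergence} and~\ref{s:divergence}, and the remaining results in Section~\ref{s:criteria}.

\section{Notation}\label{s:notation}

\subsection{General conventions}
Let $\N=\{1,2,\dots\}$, $\TT=\R/\Z$ and $e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t$ to $\Z$. Implicit constants may depend on $\A$; other dependence is shown by subscripts. Intervals of summation consist of integers, and
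\[
D_I(\xi):=\sum_{m\in I}e(m\xi),\qquad |D_I(\xi)|\le\min\bigl\{|I|,(2\|\xi\|)^{-1}\bigr\}.
\]
We write $f^*:=\sup_N\frac1N\sum_{m=1}^N|f\circ T^m|$, so that $\|f^*\|_2\lesssim\|f\|_2$ by the maximal ergodic theorem. Spectral projections and multipliers refer to the unitary operator $f\mapsto f\circ T$, whose multiplier is $e(\xi)$.

\subsection{Trees and coanalytic sets}
A \emph{tree} on $\N$ is a set of finite sequences of positive integers that is closed under taking initial segments. The trees form a compact metrizable space in the product topology. A tree is \emph{well-founded} if it has no infinite branch, or equivalently no infinite chain.

A subset of a Polish space is \emph{coanalytic} if its complement is the projection of a Borel set. It is \emph{complete} if, in addition, every coanalytic subset of $\N^\N$ is its preimage under a continuous map. Complete coanalytic sets are not Borel, and the well-founded trees form such a set \cite[Theorem~27.1]{Kec}.

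Fix an enumeration $s_1,s_2,\dots$ of the nonempty finite sequences in which every sequence comes after its nonempty proper initial segments. Write $i\preceq k$ if $s_i$ is an initial segment of $s_k$, and $i\prec k$ if moreover $i\ne k$. Thus $i\preceq k$ implies $i\le k$.

\subsection{Weights and block norms}
For the $d$-th powers let $\kappa(t)=dt^{1-1/d}$ and $\delta=1/(2d)$. For the primes let $\kappa(t)=\log t$ and $\delta=1/2$. Put $\Lambda:=\kappa\mathbf 1_\A$ and $W(M):=|\A\cap[1,M]|$. Then $\sum_{m\le M}\Lambda(m)=(1+o(1))M$, and for $2\le M'\le M$,
\[
\kappa(M)\lesssim M^{1-\delta},\qquad \kappa(M)W(M)\simeq M,\qquad W(M')\lesssim (M'/M)^\delta\, W(M).
\]

For $w\colon\N\to\{-1,1\}$ let $S_w:=\{m\in\A:w(m)=1\}$. Since $\kappa$ is nondecreasing and $\kappa(M)W(M)\lesssim M$, summation by parts shows that ordinary and $\kappa$-weighted means over $\A$ are equivalent summation methods. Hence, if $S_w$ has relative density $1/2$, then $A_N^{S_w}f(x)$ converges if and only if
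\begin{equation}\label{e:weighted}
\frac1M\sum_{m\le M}\Lambda(m)\bigl(1+w(m)\bigr)f(T^mx)
\end{equation}
converges.

For $j\ge1$ let $I_j:=[2^j,2^{j+1})$, and for a function $v$ on $I_j$ put
\[
\|v\|_{(j)}:=2^{-j}\max_{I\subseteq I_j}\ \sup_{\xi\in\TT}\Bigl|\sum_{m\in I}v(m)e(m\xi)\Bigr|,
\]
where $I$ ranges over intervals. If $M\in I_J$, $j\le J$ and $I\subseteq I_j$, then Abel's inequality gives, for any numbers $c(m)$,
\begin{equation}\label{e:abel}
\frac1{W(M)}\Bigl|\sum_{m\in I}\frac{c(m)}{\kappa(m)}\Bigr|
\lesssim2^{-\delta(J-j)}\,2^{-j}\max_{I'\subseteq I_j}\Bigl|\sum_{m\in I'}c(m)\Bigr|.
\end{equation}

\subsection{Fractions and exponential sums}
Let $\Sigma(R)\subseteq\TT$ be the set of reduced fractions with denominator at most $R$. For a reduced fraction $a/r$ put
\[
G(a/r):=\frac1r\sum_{x=1}^re(ax^d/r)\qquad\text{or}\qquad
G(a/r):=\frac1{\varphi(r)}\sum_{\substack{1\le x\le r\\(x,r)=1}}e(ax/r),
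\]
for the powers and the primes respectively. Then $|G|\le1$ and $|G(a/r)|\lesssim r^{-\delta}$.

We use the circle method in the following form. For every $K\ge1$ and all sufficiently large $j$ there is $Y\in[j^K,2^{j/10}]$ such that, for every interval $I\subseteq I_j$,
\begin{equation}\label{e:circle}
\sum_{m\in I}\Lambda(m)e(m\xi)=G(\theta)D_I(\xi-\theta)+O_K(2^jj^{-K})
\end{equation}
whenever $\theta\in\Sigma(Y)$ and $\|\xi-\theta\|\le Y2^{-j}$, while the sum is $O_K(2^jj^{-K})$ if there is no such $\theta$. This is immediate for $\A=\N$. For higher powers it follows by partial summation from Weyl's inequality and the major arc approximation, with $Y=2^{j/(10d)}$. For the primes it follows from the theorems of Vinogradov and Siegel--Walfisz, with $Y$ a large power of $j$. See \cite[Chapters~2--4]{Vau}.

Define
\[
\nu_R(m):=\sum_{\theta\in\Sigma(R)}G(\theta)e(-m\theta).
\]
Then
\begin{equation}\label{e:approx}
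\|\Lambda-\nu_R\|_{(j)}\lesssim_KR^{-\delta},\qquad1\le R\le j^K.
\end{equation}
Indeed, we may assume $j$ is large, and the exponential sum of $\nu_R$ is $\sum_{\theta\in\Sigma(R)}G(\theta)D_I(\xi-\theta)$. Suppose first that $\xi$ is within $Y2^{-j}$ of some $\theta_0\in\Sigma(Y)$. The terms with $\theta\ne\theta_0$ contribute $O(R^2Y^2)=O(2^{2j/5})$, and the main term in \eqref{e:circle} either cancels or is $O(R^{-\delta}2^j)$. For any other $\xi$, the nearest fraction contributes at most $2^j/Y$ and the rest contribute $O(R^4)$.

\section{Construction of Fourier uniform sets}\label{s:construction}

In this section we define a family of functions $u\colon\N\to[-1,1]$, called \emph{patterns}, and attach to each of them a set $S[u]\subseteq\A$. Every set in Theorems~\ref{t:reduction} and~\ref{t:size} will be of this form. Decreasing $\omega$ if necessary, we assume $\omega(M)\le(\log_2M)^{1/4}$. Our goal is the following estimate.

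\begin{proposition}\label{p:uniform}
For every pattern $u$ and every $M\ge2$,
\[
\sup_\xi\bigl|\m_M^{S[u]}(\xi)\bigr|\lesssim\omega(M)(\log M)^{-1/2}.
\]
In particular, $S[u]$ has relative density $1/2$ in $\A$.
\end{proposition}

We begin with two standard ingredients. The first replaces a bounded weight by signs.

\begin{lemma}\label{l:round}
For every $j\geq1$ and $u\colon I_j\to[-1,1]$ there is $w\colon I_j\to\{-1,1\}$ with $\|\Lambda(w-u)\|_{(j)}\lesssim2^{-\delta j/3}$.
\end{lemma}

\begin{proof}
Take independent random signs $w(m)$ with means $u(m)$. We have $\sum_{m\in I_j}\Lambda(m)^2\lesssim2^{(2-\delta)j}$. By Hoeffding's inequality, for fixed $I$ and $\xi$, the sum $\sum_{m\in I}\Lambda(m)(w(m)-u(m))e(m\xi)$ exceeds $C2^{(1-\delta/3)j}$ in modulus with probability at most $4\exp(-cC^22^{\delta j/3})$. The sum is $O(4^j)$-Lipschitz in $\xi$, so it suffices to consider $\xi\in4^{-j}\Z/\Z$. This leaves at most $16^j$ pairs $(I,\xi)$. For a large constant $C$, the union bound succeeds for every $j$.
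\end{proof}

The second supplies functions with a flat spectrum. For $q\in\N$ let
\[
g_q(t):=e\Bigl(\frac q{2\pi}\sin2\pi t\Bigr),\qquad\chi(t):=\sin^22\pi t .
\]

\begin{lemma}\label{l:chirp}
There are trigonometric polynomials $g_q^\flat$ and $g_q^\sharp$, with spectra in $\{n:1\le|n|\le q^3\}$, such that
\[
\|g_q^\flat-g_q\|_\infty+\|g_q^\sharp-\chi g_q\|_\infty\lesssim q^{-1/3},\qquad
\sup_n\bigl|\widehat{g_q^\sharp}(n)\bigr|\lesssim q^{-1/2}.
\]
\end{lemma}

\begin{proof}
For $l\ge0$, the set where $2^{-l-1}<|\sin2\pi t|\le2^{-l}$ consists of at most four arcs, of total length $O(2^{-l})$. On it, the phase $q\sin2\pi t-2\pi nt$ has second derivative $\gtrsim q2^{-l}$ in modulus, and $\chi$ has size and variation $O(4^{-l})$. Van der Corput's lemma \cite[Chapter~VIII, \S1.2]{St} gives, uniformly in $n$,
\[
|\widehat{\chi g_q}(n)|\lesssim\sum_l4^{-l}(q2^{-l})^{-1/2}\lesssim q^{-1/2}
\]
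and
\[
|\widehat{g_q}(n)|\lesssim\sum_l\min\{2^{-l},(q2^{-l})^{-1/2}\}\lesssim q^{-1/3}.
\]
Two integrations by parts show that both coefficients are $O(q^2n^{-2})$. Now delete from each Fourier series the terms with $n=0$ or $|n|>q^3$.
\end{proof}

We next choose the scales. Fix the integers
\[
B:=5/\delta,\qquad\sigma:=2B+5,
\]
and put $Q_1=J_0=\beta_0=1$. Suppose that the stages before $k$ are complete, so that $Q_k$ and $J_{k-1}$ are known. For a large integer $q_k$, still to be chosen, set
\[
Q_{k+1}:=Q_kq_k^{\sigma},\qquad\beta_k:=\frac1{Q_{k+1}},\qquad
\alpha_k:=\sum_{i\preceq k}\beta_i,\qquad R_k:=1000\sum_{i\le k}q_iQ_i,
\]
and
\[
\Phi_k(t):=\prod_{i\preceq k}g_{q_i}(Q_it),\qquad
P_k(t):=g^\sharp_{q_k}(Q_kt)\prod_{i\prec k}g_{q_i}^\flat(Q_it).
\]
Let $\eps_k:=\sup_n|\widehat{P_k}(n)|$. The spectrum of $P_k$ lies in the symmetric set
\[
\mathcal N_k:=\Bigl\{\sum_{i\preceq k}n_iQ_i:\ n_i\in\Z,\ 1\le|n_i|\le q_i^3\Bigr\}.
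\]
By Lemma~\ref{l:chirp} there is $C_k\ge1$, depending on the earlier stages \emph{but not on $q_k$}, with
\[
\eps_k\le C_kq_k^{-1/2},\qquad R_k\le C_kq_k,\qquad|\mathcal N_k|\le C_kq_k^3 .
\]
Choose $\gamma_k\in\N$ with $C_k^32^{-\delta\gamma_k}\le2^{-k}$, and reserve for stage $k$ the blocks $I_j$ with $j$ in
\[
\JJ_k:=\{\gamma_kt:\ t\in\Z,\ 4R_k\le t<8R_k\},\qquad J_k:=\max\JJ_k .
\]
Every $j\in\JJ_k$ satisfies $q_k\le j\le8\gamma_kC_kq_k$. Since $\omega$ tends to infinity, we can now fix $q_k$ so large that
\begin{enumerate}
\item[(a)] $q_k\ge\max\{8Q_k,\ e^{kQ_k},\ 2^{J_{k-1}+1},\ 2^{\gamma_k}\}$;
\item[(b)] both approximation errors in Lemma~\ref{l:chirp}, for $q=q_k$, are at most $2^{-k}/200$;
\item[(c)] $\eps_k\le q_k^{-1/3}$ and $|\mathcal N_k|\eps_k\le q_k^3$;
\item[(d)] $\eps_k\le\omega(2^j)j^{-1/2}$ and $j^{2B}\le q_k^{2B+1}$ for all $j\in\JJ_k$.
\end{enumerate}
This completes stage $k$.

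We record some consequences. By (a), $\min\JJ_{k+1}>2J_k$. So the sets $\JJ_k$ are disjoint, and each $j\in\JJ_k$ is at distance at least $\gamma_k$ from the next reserved index. Also
\begin{equation}\label{e:sizes}
Q_{k+1}\le q_k^{\sigma+1}\le j^{\sigma+1}\quad(j\in\JJ_k),\qquad
\sum_k2^{-\delta\gamma_k}|\JJ_k|\,\eps_k^2\le4 .
\end{equation}
By (b) and the definition of $R_k$,
\begin{equation}\label{e:Pk}
\|P_k-\chi(Q_k\,\cdot)\Phi_k\|_\infty\le e^{1/200}-1\le\frac1{100},\qquad
\|\Phi_k'\|_\infty\le\frac{2\pi R_k}{1000}.
\end{equation}

The frequencies of stage $k$, and a neighborhood of them, are
\[
\Xi_k:=\{n\alpha_k:n\in\mathcal N_k\}\subseteq\TT,\qquad
Z_k:=\{\xi\in\TT:\operatorname{dist}(\xi,\Xi_k)<\beta_k/4\}.
\]
The following lemma is the heart of the construction. Its proof reads the ancestors of a node from the digits of its frequencies.

\begin{lemma}\label{l:digits}
\textup{(i)} If $k<k'$ and $Z_k\cap Z_{k'}\neq\varnothing$, then $k\prec k'$.

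\textup{(ii)} For $0<\rho\le1$, the set $\Xi:=\bigcup_k\Xi_k$ is covered by at most $\rho^{-\delta/2}$ arcs of length $\rho$.

\textup{(iii)} For $j\in\JJ_k$, the map $(\theta,n)\mapsto\theta+n\alpha_k\in\TT$ is injective on $\Sigma(j^B)\times\mathcal N_k$.
\end{lemma}

\begin{proof}
Put $\Delta_l:=\sum_{i\le l}q_i^3Q_i$. Induction using $q_l\geq8Q_l$ gives $\Delta_l\le q_l^4/4<Q_{l+1}$. Consequently
\begin{equation}\label{e:tail}
\sum_{l>k}\Delta_l\beta_l\le\frac14\sum_{l>k}\frac{q_l^{4-\sigma}}{Q_l}\le\frac12\,q_{k+1}^{4-\sigma}\beta_k\qquad(k\ge0).
\end{equation}
Let $n=\sum_{i\preceq k}n_iQ_i\in\mathcal N_k$. Since $Q_i\beta_l\in\Z$ for $i>l$, we have
\[
n\alpha_k\equiv\sum_{l\geq1}d_l\beta_l\pmod1,\qquad
d_l:=\begin{cases}\sum_{i\preceq l}n_iQ_i,&l\preceq k,\\0,&\text{otherwise.}\end{cases}
\]
Here $|d_l|\le\Delta_l$. Moreover $d_l\ne0$ for $l\preceq k$, because $|n_lQ_l|\ge Q_l>\Delta_{l-1}$.

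(i) Suppose that $k<k'$ and $k\not\prec k'$, and let $\eta\in\Xi_k$, $\eta'\in\Xi_{k'}$. Then $Q_k\eta\equiv d_kq_k^{-\sigma}$ with $1\le|d_k|\le q_k^4/4$, so $\|Q_k\eta\|\ge Q_k\beta_k$. The $k$-th digit of $\eta'$ vanishes, so $\|Q_k\eta'\|\le Q_k\beta_k/2$ by \eqref{e:tail}. Hence $\|\eta-\eta'\|\ge\beta_k/2$, and $Z_k\cap Z_{k'}=\varnothing$.

(ii) Let $k$ be the largest index with $q_k^{4-\sigma}\ge\rho$, or $k=0$ if there is none. By \eqref{e:tail}, the digits beyond the $k$-th contribute at most $\rho/2$. For $k=0$ one arc suffices. Otherwise the number of choices for the first $k$ digits is at most
\[
\prod_{l\le k}q_l^4\le Q_kq_k^4\le q_k^5\le\rho^{-5/(\sigma-4)}\le\rho^{-\delta/2}.
\]

(iii) Suppose that $\theta+n\alpha_k=\theta'+n'\alpha_k$, where $\theta,\theta'$ have denominators $r,r'$. Multiplying by $rr'Q_k$ gives $rr'(n-n')q_k^{-\sigma}\in\Z$. By (d) this number has modulus at most $q_k^{2B+1}\cdot\frac12q_k^4\cdot q_k^{-\sigma}=\frac12$. Thus $n=n'$, and then $\theta=\theta'$.
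\end{proof}

\begin{definition}
For a fourth root of unity $\zeta$ and $\tau\in\TT$, let
\[
u_{k,\zeta,\tau}(m):=\tfrac12\operatorname{Re}\bigl(\zeta\,\overline{P_k(\tau+m\alpha_k)}\bigr)\in[-1,1].
\]
A \emph{pattern} is a function $u$ on $\N$ that vanishes outside the reserved blocks and, on each $I_j$ with $j\in\JJ_k$, either vanishes or equals some $u_{k,\zeta,\tau}$. For each $j$ and each possible restriction $u|_{I_j}$, fix once and for all signs $w|_{I_j}$ as in Lemma~\ref{l:round}. Put $w(1)=1$ and $S[u]:=S_w$.
\end{definition}

Expanding $P_k$, we have
\[
u_{k,\zeta,\tau}(m)=\sum_{\eta\in\Xi_k}c_\eta e(-m\eta),\qquad
c_{n\alpha_k}=\tfrac14\Bigl(\zeta\,\overline{\widehat{P_k}(n)}+\bar\zeta\,\widehat{P_k}(-n)\Bigr)e(-n\tau).
\]
In particular, $|c_\eta|$ does not depend on $\tau$, and by (c),
\begin{equation}\label{e:coeff}
|c_\eta|\le\eps_k,\qquad\sum_{\eta\in\Xi_k}|c_\eta|\le j^3\qquad(j\in\JJ_k).
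\end{equation}

\begin{lemma}\label{l:block}
Let $j\in\JJ_k$ and $u=u_{k,\zeta,\tau}$. For every $\xi$ there are $\theta\in\Sigma(j^B)$ and $\eta\in\Xi_k$, depending only on $j$ and $\xi$, such that for all intervals $I\subseteq I_j$,
\begin{equation}\label{e:oneterm}
\sum_{m\in I}\Lambda(m)u(m)e(m\xi)=G(\theta)c_\eta D_I(\xi-\theta-\eta)+O(2^jj^{-2}).
\end{equation}
Moreover, for $1\le R\le j^B$,
\begin{equation}\label{e:blocknorm}
\|\Lambda u\|_{(j)}\lesssim\eps_k+j^{-2},\qquad
\|(\Lambda-\nu_R)u\|_{(j)}\lesssim R^{-\delta}\eps_k+j^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:approx} and \eqref{e:coeff}, $\|(\Lambda-\nu_{j^B})u\|_{(j)}\lesssim j^3j^{-\delta B}=j^{-2}$. Next,
\[
\sum_{m\in I}\nu_{j^B}(m)u(m)e(m\xi)=\sum_{\theta\in\Sigma(j^B)}\sum_{\eta\in\Xi_k}G(\theta)c_\eta D_I(\xi-\theta-\eta).
\]
By Lemma~\ref{l:digits}(iii) and \eqref{e:sizes}, the points $\theta+\eta$ are distinct fractions with denominators at most $j^{B+\sigma+1}$. Choose one that is nearest to $\xi$. All the others are at distance at least $\frac12j^{-2(B+\sigma+1)}$ from $\xi$, so together they contribute $j^{O(1)}$. This proves \eqref{e:oneterm} and the first bound in \eqref{e:blocknorm}. For the second, apply the same argument to $\nu_{j^B}-\nu_R$, whose coefficients are $O(R^{-\delta})$.
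\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:uniform}]
Lemma~\ref{l:round}, \eqref{e:blocknorm} and (d) give $\|\Lambda w\|_{(j)}\lesssim\omega(2^j)j^{-1/2}$ for every $j$. Hence, for $M\in I_J$, \eqref{e:abel} yields
\[
\bigl|\m_M^{S[u]}(\xi)\bigr|\lesssim\frac1{W(M)}+\sum_{j=1}^J2^{-\delta(J-j)}\omega(2^j)j^{-1/2}\lesssim\omega(M)J^{-1/2}.
\]
The statement about density is the case $\xi=0$.
\end{proof}

We can now define the map in Theorem~\ref{t:reduction}. As $|\JJ_k|=4R_k$, we may fix a bijection
\[
\JJ_k\ni j\longmapsto(\zeta_j,\tau_j)\in\{\zeta:\zeta^4=1\}\times R_k^{-1}\Z/\Z .
\]
Given a tree $\Tree$, let $u^\Tree$ equal $u_{k,\zeta_j,\tau_j}$ on $I_j$ whenever $s_k\in\Tree$ and $j\in\JJ_k$, and let it vanish elsewhere. Put
\[
S(\Tree):=S[u^\Tree].
\]
Whether a given integer lies in $S(\Tree)$ depends on at most one coordinate of $\Tree$, so this map is continuous. Proposition~\ref{p:uniform} gives Theorem~\ref{t:reduction}(i).

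\section{Pointwise convergence for well-founded trees}\label{s:convergence}

Here we establish part (ii) of Theorem~\ref{t:reduction}.

\begin{proposition}\label{p:good}
If $\Tree$ is well-founded, then $S(\Tree)\in\mathcal G_p$ for every admissible $p$.
\end{proposition}

Given a system, intervals $I_j'\subseteq I_j$ and a function $v\colon\N\to\CC$, write
\[
L_j[v]f:=2^{-j}\sum_{m\in I_j'}v(m)\,f\circ T^m .
\]
Call $v$ \emph{negligible} if $L_j[v]f\to0$ almost everywhere for every system, every choice of intervals and every bounded $f$. Negligible functions form a vector space. The spectral theorem gives $\|L_j[v]f\|_2\le\|v\|_{(j)}\|f\|_2$, so
\begin{equation}\label{e:l2}
\sum_j\|v\|_{(j)}^2<\infty\quad\Longrightarrow\quad v\text{ is negligible}.
\end{equation}

\begin{lemma}\label{l:full}
Suppose that $v$ is bounded and $\Lambda v$ is negligible. Then, for admissible $p$ and $f\in L^p(X)$,
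\[
\frac1M\sum_{m\le M}\Lambda(m)v(m)f(T^mx)\longrightarrow0\quad\text{almost everywhere.}
\]
In particular, if $S_w$ has relative density $1/2$ and $\Lambda w$ is negligible, then $S_w\in\mathcal G_p$.
\end{lemma}

\begin{proof}
Let $f$ be bounded. Taking $I_j'=[2^j,\rho2^j)$ for rational $\rho\in(1,2]$, we find that almost everywhere the sum over $m<\rho2^j$ is $o(2^j)$ for each such $\rho$. Since $\sum_{m\le M}\Lambda(m)=(1+o(1))M$, the claim follows by using a fine finite set of values of $\rho$.

For general $f$, take a bounded $f'$. The upper limit of the modulus of the averages is at most
\[
\|v\|_\infty\lim_{M\to\infty}\frac1M\sum_{m\le M}\Lambda(m)|f-f'|(T^mx).
\]
This limit exists almost everywhere because $\A\in\mathcal G_p$. By Fatou's lemma its integral is at most $\|f-f'\|_1$, which can be made arbitrarily small. The last assertion follows from \eqref{e:weighted}.
\end{proof}

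\begin{remark}\label{r:sharp}
If $\sup_\xi|\m_M^{S_w}(\xi)|\lesssim(\log M)^{-\gamma}$ with $\gamma>1/2$, then partial summation gives $\|\Lambda w\|_{(j)}\lesssim j^{-\gamma}$. So $S_w\in\mathcal G_p$ for admissible $p$, by \eqref{e:l2} and Lemma~\ref{l:full}. Similarly, let $S_w$ and $S_{w'}$ have relative density $1/2$, and suppose that the series in Theorem~\ref{t:size} converges without the inner absolute values. Then $\Lambda(w-w')$ is negligible, and the two sets are good or not good together.
\end{remark}

For $l\ge0$ let $\Sigma_l:=\Sigma(2^l)\setminus\Sigma(2^{l-1})$, so that $\Sigma_0=\{0\}$. For a pattern $u$ and a fraction $\theta$, put $u^\theta(m):=e(-m\theta)u(m)$. The next lemma gains a power of the denominator, because the set $\Xi$ is thin. The use of a common period in its proof goes back to Bourgain \cite{B1}.

\begin{lemma}\label{l:maximal}
For every pattern $u$, every $l\ge0$ and every $f\in L^2(X)$,
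\[
\Bigl\|\sup_{j\ge4^l}\Bigl|\sum_{\theta\in\Sigma_l}G(\theta)L_j[u^\theta]f\Bigr|\Bigr\|_2\lesssim2^{-\delta l/2}\|f\|_2 .
\]
\end{lemma}

\begin{proof}
Let $U$ be the $4^{-l}$-neighborhood of $\Xi$, and let $f_\theta$ be the spectral projection of $f$ to $\theta+U$. By Lemma~\ref{l:digits}(ii), $U$ is covered by at most $2^{\delta l}$ arcs of length $3\cdot4^{-l}$. The set $\Sigma_l$ is $4^{-l}$-separated, so no point lies in more than $4\cdot2^{\delta l}$ of the sets $\theta+U$. Therefore
\begin{equation}\label{e:overlap}
\sum_{\theta\in\Sigma_l}|G(\theta)|^2\|f_\theta\|_2^2\lesssim2^{-\delta l}\|f\|_2^2 .
\end{equation}

Let $j\geq4^l$. By \eqref{e:coeff}, the multiplier of $L_j[u^\theta]$ has modulus at most $j^34^l2^{-j}\le j^42^{-j}$ outside $\theta+U$. As $|\Sigma_l|\le4^l\le j$, replacing $f$ by $f_\theta$ in each term costs $O(2^{-\delta l}j^52^{-j}\|f\|_2)$ in $L^2$. These errors sum to an acceptable amount.

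Put $H:=(2^l)!\le2^j$. Give $X\times\Z/H\Z$ the product probability measure and the transformation $(x,y)\mapsto(Tx,y+1)$, and define
\[
F(x,y):=\sum_{\theta\in\Sigma_l}G(\theta)e(-y\theta)f_\theta(x).
\]
By orthogonality in $y$, $\|F\|_2^2$ is the left-hand side of \eqref{e:overlap}. For each $0\le y<H$ we have $I_j-y\subseteq[1,2^{j+1}]$. Since $|u|\le1$, it follows that
\[
\Bigl|\sum_{\theta\in\Sigma_l}G(\theta)L_j[u^\theta]f_\theta(x)\Bigr|
\le2^{-j}\sum_{m\in I_j}|F(T^mx,m)|\le2F^*(T^yx,y).
\]
Take the supremum over $j\geq4^l$, square, integrate in $x$ and average in $y$. The result is at most $4\|F^*\|_2^2\lesssim\|F\|_2^2$.
\end{proof}

This reduces goodness to a statement about averages over all integers.

\begin{lemma}\label{l:transfer}
Let $u$ be a pattern such that $u^\theta$ is negligible for every fraction $\theta$. Then $S[u]\in\mathcal G_p$ for every admissible $p$.
\end{lemma}

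\begin{proof}
By Lemmata~\ref{l:round} and~\ref{l:full} and \eqref{e:l2}, it suffices to show that $\Lambda u$ is negligible. Let $\ell(j):=\lfloor\log_4j\rfloor$, and define $v:=\nu_{2^{\ell(j)}}u$ on $I_j$. For $j\in\JJ_k$ we have $4^{\ell(j)}\ge j/4\ge2^{\gamma_k}/4$ by (a). So \eqref{e:blocknorm} and \eqref{e:sizes} give
\[
\sum_j\|\Lambda u-v\|_{(j)}^2\lesssim\sum_k2^{-\delta\gamma_k}|\JJ_k|\eps_k^2+\sum_jj^{-4}<\infty .
\]
It remains to treat
\[
L_j[v]f=\sum_{l:\,4^l\le j}\ \sum_{\theta\in\Sigma_l}G(\theta)L_j[u^\theta]f .
\]
For any fixed $l_0$, the terms with $l\le l_0$ tend to zero almost everywhere by hypothesis. Lemma~\ref{l:maximal} then gives $\|\limsup_j|L_j[v]f|\|_2\lesssim2^{-\delta l_0/2}\|f\|_2$. Let $l_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:good}]
Let $u=u^\Tree$, fix a fraction $\theta$, and let $\mathfrak m_j$ be the multiplier of $L_j[u^\theta]$. It vanishes unless $j\in\JJ_k$ for some $k$ with $s_k\in\Tree$. For such $j$, \eqref{e:coeff} and \eqref{e:sizes} give
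\[
|\mathfrak m_j(\xi)|\le\mathbf 1_{Z_k}(\xi-\theta)+2^{1-j}j^{\sigma+4}.
\]
Fix $\xi$. By Lemma~\ref{l:digits}(i), the nodes $s_k\in\Tree$ with $\xi-\theta\in Z_k$ form a chain. This chain is finite, because $\Tree$ is well-founded. Hence
\[
\Theta(\xi):=\sum_j|\mathfrak m_j(\xi)|^2<\infty\qquad\text{for every }\xi\in\TT .
\]

Given $f\in L^2(X)$, let $f_n$ be its spectral projection to $\{\Theta\le n\}$. Then $f_n\to f$ in $L^2$, and $\sum_j\|L_j[u^\theta]f_n\|_2^2\le n\|f\|_2^2$. So $L_j[u^\theta]f_n\to0$ almost everywhere, and consequently
\[
\limsup_j|L_j[u^\theta]f|\le2(f-f_n)^* .
\]
The right-hand side tends to zero in $L^2$. Thus $u^\theta$ is negligible, and Lemma~\ref{l:transfer} applies.
\end{proof}

\section{Failure of pointwise convergence along infinite branches}\label{s:divergence}

Suppose that $\Tree$ has an infinite branch, and let $\mathcal B$ be the set of indices of its nonempty initial segments. For $k\in\mathcal B$ we have $\{i:i\preceq k\}=\mathcal B\cap[1,k]$. Define
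\[
\alpha:=\sum_{l\in\mathcal B}\beta_l,\qquad\phi_l(x):=\frac{q_l}{2\pi}\sin(2\pi Q_lx),\qquad
h(x):=\sum_{l\in\mathcal B}\bigl(\phi_l(x+\alpha)-\phi_l(x)\bigr).
\]
The following proposition completes the proof of Theorem~\ref{t:reduction}.

\begin{proposition}\label{p:bad}
The function $h$ is entire. For $T(x,y)=(x+\alpha,y+h(x))$ and $f(x,y)=e(y)$, the averages $A_N^{S(\Tree)}f$ diverge at every point of $\TT^2$.
\end{proposition}

\begin{proof}
The function $\phi_l$ has period $1/Q_l$, and $\alpha$ is within $2\beta_l$ of a multiple of $1/Q_l$. Hence, for $z\in\CC$ and $m\in\N$,
\begin{equation}\label{e:cobound}
|\phi_l(z+m\alpha)-\phi_l(z)|\le2m\,q_l^{1-\sigma}e^{2\pi Q_l|\operatorname{Im}z|}.
\end{equation}
Since $q_l\ge e^{lQ_l}$, the series for $h$ converges uniformly on horizontal strips. So $h$ is entire. The map $T$ preserves Lebesgue measure, and
\[
f\bigl(T^m(x,y)\bigr)=e\Bigl(y+\sum_{l\in\mathcal B}\bigl(\phi_l(x+m\alpha)-\phi_l(x)\bigr)\Bigr).
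\]

Fix $(x,y)$. Below, $o(1)$ refers to $k\to\infty$ in $\mathcal B$. We first approximate the orbit by a periodic sequence for $m\le2^{J_k+1}\le q_{k+1}$. By \eqref{e:cobound}, the terms with $l>k$ contribute $o(1)$ to the phase. In the remaining terms, replacing $\alpha$ by $\alpha_k$ changes the phase by at most
\[
2m\beta_{k+1}\sum_{l\le k}q_lQ_l\le2q_{k+1}\beta_{k+1}Q_{k+1}=o(1).
\]
Choose $\tau\in R_k^{-1}\Z/\Z$ with $\|x-\tau\|\le1/R_k$, and put
\[
\lambda:=e(y)\overline{\Phi_k(x)},\qquad\Psi(m):=\Phi_k(\tau+m\alpha_k).
\]
The derivative bound in \eqref{e:Pk} shows that, for large $k\in\mathcal B$,
\begin{equation}\label{e:orbit}
\bigl|f\bigl(T^m(x,y)\bigr)-\lambda\Psi(m)\bigr|\le\frac{2\pi}{1000}+o(1)\le\frac1{100}\qquad(m\le2^{J_k+1}).
\end{equation}

Next we compute averages of periodic sequences. If $v$ has period $Q_{k+1}$, write $v(m)=\sum_\theta\widehat v(\theta)e(m\theta)$ over $\theta\in\beta_k\Z/\Z$, and set $\langle v\rangle:=\sum_\theta\widehat v(\theta)G(\theta)$. By \eqref{e:sizes} and \eqref{e:circle} with $K=\sigma+2$,
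\begin{equation}\label{e:periodic}
2^{-j}\sum_{m\in I_j}\Lambda(m)v(m)=\langle v\rangle+O(\|v\|_\infty/j)\qquad(j\ge q_k).
\end{equation}
Letting $j\to\infty$ shows that $|\langle v\rangle|\le\|v\|_\infty$.

Let $w$ be the signs defining $S(\Tree)$, and consider the block averages
\[
E_j:=2^{-j}\sum_{m\in I_j}\Lambda(m)\bigl(1+w(m)\bigr)f\bigl(T^m(x,y)\bigr).
\]
For each fourth root of unity $\zeta$, let $j(\zeta)\in\JJ_k$ be the index with label $(\zeta,\tau)$. For $j=j(\zeta)$, the sequence $\Psi$ is a sum of at most $j^{\sigma+1}$ characters with coefficients of modulus at most one. So Lemma~\ref{l:round} allows us to replace $w\Psi$ by $u_{k,\zeta,\tau}\Psi$ at a cost of $o(1)$. Together with \eqref{e:orbit} and \eqref{e:periodic}, this gives
\[
\bigl|E_{j(\zeta)}-\lambda\bigl\langle(1+u_{k,\zeta,\tau})\Psi\bigr\rangle\bigr|\le\frac2{100}+o(1).
\]
Since $\sum_\zeta\bar\zeta=\sum_\zeta\bar\zeta^2=0$, we have
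\[
\sum_\zeta\bar\zeta\,\bigl(1+u_{k,\zeta,\tau}(m)\bigr)\Psi(m)=\bigl(\overline{P_k}\,\Phi_k\bigr)(\tau+m\alpha_k).
\]
By \eqref{e:Pk}, this is within $1/100$ of $\chi(Q_k\tau+mq_k^{-\sigma})$. As $\chi(t)=\frac12-\frac12\cos4\pi t$ and $G(\pm2q_k^{-\sigma})=o(1)$, the functional $\langle\cdot\rangle$ takes the value $\frac12+o(1)$ on the latter sequence. Altogether,
\[
\Bigl|\sum_\zeta\bar\zeta E_{j(\zeta)}\Bigr|\ge\frac12-\frac1{100}-\frac8{100}-o(1).
\]
If the averages \eqref{e:weighted} converged at $(x,y)$, then so would $E_j$, and the left-hand side would tend to zero. Hence they diverge, and so do the averages $A_N^{S(\Tree)}f(x,y)$.
\end{proof}

\section{Failure of criteria for goodness}\label{s:criteria}

We deduce the remaining statements of the introduction. We shall use the fact that, for a Borel set $\mathcal C$ in a product of two Polish spaces, the measure $\nu(\mathcal C_S)$ of a section is a Borel function of the pair $(S,\nu)$ \cite[Theorem~17.25]{Kec}.

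\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\mathcal M_p$ be the set of shift-invariant probability measures on $\CC^\Z$ under which the zeroth coordinate lies in $L^p$. It is Borel in the Polish space of probability measures. Let $\mathcal C$ be the Borel set of pairs $(S,z)$, with $S=\{a_1<a_2<\cdots\}$ and $z\in\CC^\Z$, for which $\frac1N\sum_{n\le N}z_{a_n}$ converges. Pushing a system forward by $x\mapsto(f(T^mx))_{m\in\Z}$ shows that
\[
S\in\mathcal G_p\iff\nu(\mathcal C_S)=1\text{ for every }\nu\in\mathcal M_p .
\]
Thus $\mathcal G_p$ is coanalytic. By Theorem~\ref{t:reduction}, for admissible $p$ we have $S(\Tree)\in\mathcal G_p$ exactly when $\Tree$ is well-founded. This proves completeness inside $\A$. The choice $\A=\N$ covers every $1\le p\le\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:size}]
Let $\Tree$ be the tree of all finite sequences and $S:=S(\Tree)$. By Proposition~\ref{p:bad}, $S\notin\mathcal G_\infty$. Let $u$ be the pattern obtained from $u^\Tree$ by replacing every $\tau_j$ with $0$, and put $S':=S[u]$.

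We first check the hypothesis of Lemma~\ref{l:transfer} for $u$. Fix a fraction $\theta$ with denominator $r$ and a bounded function $f$. The sequence $v(m)=e(-m\theta)u_{k,\zeta,0}(m)$ has period $H=rQ_{k+1}$, and its Fourier coefficients on $\Z/H\Z$ have modulus at most $\eps_k$. Put
\[
F_{k,\zeta}:=\frac1H\sum_{0\le m<H}v(m)\,f\circ T^m .
\]
The spectral theorem, (c) and \eqref{e:sizes} give
\[
\|F_{k,\zeta}\|_2\le\eps_k\sup_\xi\sum_{b=1}^H\frac{|D_{[0,H)}(\xi-b/H)|}H\,\|f\|_2
\lesssim_rq_k^{-1/3}(\log q_k)\|f\|_2 .
\]
Now let $j\in\JJ_k$ with $\zeta_j=\zeta$. Cut $I_j'$ into complete periods $[tH,(t+1)H)$ and at most $2H$ further points. This gives
\[
|L_j[u^\theta]f|\le2F_{k,\zeta}^*+2rj^{\sigma+1}2^{-j}\|f\|_\infty,
\]
where the maximal function is taken for $T^H$. Since $\sum_{k,\zeta}\|F_{k,\zeta}^*\|_2^2<\infty$, the function $u^\theta$ is negligible. Hence $S'\in\mathcal G_p$ for admissible $p$.

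We now compare the exponential sums. Let $M\in I_J$, and split both sums into dyadic blocks using \eqref{e:abel}. The term $m=1$, the errors from Lemma~\ref{l:round} and the errors in \eqref{e:oneterm} contribute $O(J^{-2})$ in total. What remains of a reserved block $j\le J$ is
\[
\frac{G(\theta)c_\eta}{W(M)}\sum_{m\in I_j,\ m\le M}\frac{e(m(\xi-\theta-\eta))}{\kappa(m)} .
\]
Its modulus is the same for $S$ and $S'$, because $|c_\eta|$ does not depend on $\tau$. We use this for the last reserved block with $j\le J$, if there is one. Any earlier index $j\in\JJ_k$ satisfies $J-j\ge\gamma_k$ and contributes $O(2^{-\delta(J-j)}\eps_k)$. Therefore
\[
\Bigl||\m_M^S(\xi)|-|\m_M^{S'}(\xi)|\Bigr|\lesssim J^{-2}+\sum_k\sum_{j\in\JJ_k,\ j\le J}2^{-\delta(J-j)/2}\,2^{-\delta\gamma_k/2}\eps_k .
\]
The right-hand side is square-summable in $J$, by Young's inequality and \eqref{e:sizes}.
\end{proof}

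\begin{proof}[Proof of Corollary~\ref{c:tests}]
Take $\A=\N$ in Theorem~\ref{t:reduction}.

(a) Consider the trees $\Tree$ for which $A_N^{S(\Tree)}f$ converges almost everywhere for every integrable $f$ on each of the given systems. Since $S(\Tree)$ has positive density, the maximal ergodic theorem shows that it suffices to test a countable dense set of functions on each system. These trees therefore form a Borel set. It contains all well-founded trees, so it must also contain a tree with an infinite branch. The corresponding set $S(\Tree)$ is as required.

(b) For a fixed $\rho$ and a fixed constant, the variational estimate is a closed condition on $S$. As $\mathcal V^\rho$ decreases in $\rho$, the trees for which $S(\Tree)$ satisfies some such estimate form a Borel set. By Calder\'on's transference principle \cite{Cal}, the estimate implies $S(\Tree)\in\mathcal G_2$, so all these trees are well-founded. The well-founded trees do not form a Borel set, so one of them is omitted.
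\end{proof}

\end{document}
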